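# The KPZ fixed point for the sound mode of interacting oscillators with exchange noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Bernardin–Stoltz chain on $\mathbb Z$ with the Toda potential. This is a Hamiltonian system with exchange noise that conserves volume and energy. Let the Hamiltonian part have strength $n^{-\kappa}$ and let the inverse temperature be $n^{-b}$, with $\kappa,b\ge0$. The stochastic Burgers equation appears at $\kappa+b=1/2$. We prove that, whenever $0<\kappa+b<1/2$, the fluctuation field of the sound mode converges in the time scale $n^{3/2+\kappa+b}$ to the stationary KPZ fixed point, in the sense of finite-dimensional distributions. This proves, except at one endpoint, a conjecture stated by Gonçalves and Hayashi. At high temperature the result extends to a class of other potentials.

## 1. Introduction

A basic task of statistical mechanics is to obtain the large-scale fluctuations of conserved quantities from a microscopic dynamics. For one-dimensional Hamiltonian chains these fluctuations are expected to be anomalous and universal. To make the question tractable, one usually adds a noise that respects the conservation laws.

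Nonlinear fluctuating hydrodynamics [22] predicts the answer. One diagonalizes the Euler equations and follows each normal mode at its own velocity. A mode whose current contains its own square should spread like $t^{2/3}$, with Kardar–Parisi–Zhang (KPZ) statistics. Spohn and Stoltz [23] developed this prediction for two conservation laws and tested it numerically.

Two limits must be distinguished. The stochastic Burgers (SB) equation arises when the nonlinearity is sent to zero at one critical rate. The KPZ fixed point [16, 7] is the large-scale limit of that equation, and it is the object that the theory predicts. Convergence to it is known for exactly solvable models such as TASEP [16], the KPZ equation [21, 24, 25] and ASEP [1]. These models are monotone and have one conserved quantity. For noisy oscillator chains, the results we know of stop at the SB equation [2, 9, 14].

We consider the model of Bernardin and Stoltz [5]. For the harmonic potential its energy follows a $3/2$-stable law [4]. For the Toda potential, Bernardin and Gonçalves [3] proved superdiffusive bounds. Ahmed, Bernardin, Gonçalves and Simon [2] multiplied the Hamiltonian part by $n^{-\kappa}$ and accelerated time by $n^a$. They obtained the SB equation for the sound mode at $(\kappa,a)=(1/2,2)$, and showed that this mode does not evolve when $\kappa<1/2$ and $a<\frac43(1+\kappa)$. Gonçalves and Hayashi [9] derived the SB equation for more general potentials at inverse temperature $n^{-b}$, with $1/4<b<1/2$. They conjectured [9, Figures 2 and 4] that nothing happens below the line
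$$a=\tfrac32+\kappa+b,\qquad \kappa+b<\tfrac12,$$
and that the KPZ fixed point appears on it.

We prove this for the Toda potential whenever $\kappa+b>0$. We thus cover any fixed temperature with $\kappa>0$, and a Hamiltonian part of order one with $b>0$. For other potentials of the type considered in [9] we obtain a segment of the line for each $b\in(1/4,1/2)$, and the whole line for $b>3/10$. The endpoint $\kappa=b=0$ remains open.

Following the strategy of Quastel and Sarkar [21], we compare the generator with a solvable one and estimate the difference by Dirichlet forms. Here the two generators act on different spaces, and the noise conserves every one-site function. We expand in Laguerre polynomials, as in [3], and read the Wiener chaos kernels of the SB equation as Laguerre kernels. Coinciding points are treated in the spirit of [15]. One error term is invisible to the noise, and we control it by a commutator of the noise with the Hamiltonian flow.

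This comparison loses a power of the chaos degree. The known bounds on that degree [13] grow exponentially in time and are useless on our scale. The main new ingredient is a bound that survives up to the fixed point scale. We obtain it from a Pitman transform that commutes with the KPZ semigroup and contracts high degrees.

### Organization of the Paper

Section 2 contains the model and the results. Section 3 proves the bound on the chaos degree. Section 4 introduces the Laguerre expansion, and Section 5 compares the generators. The main theorems are proved in Sections 6 and 7.

### Notation

We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of the scaling parameter. Unmarked norms and inner products are those of the relevant $L^2$ space. For a function $H$ on $\mathbb R$ we put $H(x,x')=H(x')-H(x)$.

## 2. Statement of Results

### 2.1. Model Description

Let $V(\eta)=e^{-\eta}-1+\eta$, $V_\beta(\eta)=\beta^{-2}V(\beta\eta)$ and $\xi_x=V_\beta'(\eta_x)$. Let $\mathsf E_{x,x'}$ be the operator that exchanges $\eta_x$ and $\eta_{x'}$. The generator on $\mathbb R^{\mathbb Z}$ is
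$$L=S+\alpha A,\qquad S=\frac12\sum_x(\mathsf E_{x,x+1}-1),\qquad A=\sum_x(\xi_{x-1}-\xi_{x+1})\partial_{\eta_x}.$$
It conserves the volume $\sum\eta_x$ and the energy $\sum V_\beta(\eta_x)$. The sound mode is the conserved combination $\xi_x=\eta_x-\beta V_\beta(\eta_x)$.

### 2.2. Invariant Measure and Energy Inequality

Fix $\lambda\in\mathbb R$ with $\lambda\beta<1$. The product measure $\nu$ with marginal proportional to $\exp(-V_\beta(\eta)+\lambda\eta)\,d\eta$ is invariant. Put
$$\sigma=\sqrt{1-\lambda\beta},\qquad s=\frac\beta\sigma,\qquad y_x=\frac{\xi_x-\lambda}{\sigma},\qquad z_x=\beta^{-2}e^{-\beta\eta_x}=s^{-2}(1-sy_x).$$
Under $\nu$, $z_x$ has the Gamma law of shape $s^{-2}$, and $y_x$ has mean zero and variance one.

The infinite dynamics was constructed in [3]. We use it as the limit of the dynamics on the rings $\{-N,\dots,N\}$ with common initial data and clocks. To see that this limit exists, note that exchanges leave $\sum z_x^8$ unchanged. Stationarity then gives $\max z_x\le N^{1/2}$ on a fixed time interval, except with probability $O(N^{-3})$. Until this bound fails, Gronwall's lemma for the expectation of $\sum_x e^{-|x|}|z_x-z_x'|$ shows that consecutive rings differ by $O(e^{-N/2})$ at a fixed site.

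The limit is a strongly continuous contraction semigroup on $L^2(\nu)$. Local polynomials in $z$ belong to the domain of $L$. By lower semicontinuity, the energy identity on rings gives
$$D(F):=\frac14\sum_x\|\mathsf E_{x,x+1}F-F\|^2\le-\langle F,L^*F\rangle \tag{2.1}$$
for every $F$ in the domain of $L^*$.

### 2.3. Main Results

Let $\alpha$ and $\beta$ depend on $n$. The sound velocity, the nonlinear coupling and the time scale are
$$c=2\alpha\sigma^2,\qquad \varepsilon=cs=2\alpha\beta\sigma,\qquad T_n=n^{3/2}/\varepsilon .$$

**Assumption 2.1.** The sequences $\alpha$, $\beta$ and $1/\sigma$ are positive and bounded. For some $\delta_0>0$ and all large $n$, we have $n^{-1/2+\delta_0}\le\varepsilon\le n^{-\delta_0}$.

For $\alpha\asymp n^{-\kappa}$ and $\beta\asymp n^{-b}$, the last condition reads $0<\kappa+b<1/2$, and $T_n\asymp n^{3/2+\kappa+b}$. For $\varphi\in\mathcal S(\mathbb R)$ define
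$$\mathcal X^n_t(\varphi)=\frac1{\sqrt n}\sum_x y_x(T_nt)\,\varphi\Big(\frac{x-cT_nt}{n}\Big).$$

Let $\mathcal L$ be the directed landscape [7] and $\mathfrak h_0$ an independent standard two-sided Brownian motion. We normalize the KPZ fixed point as
$$\mathfrak h_t(x)=2^{-1/2}\sup_{x'}\big\{\sqrt2\,\mathfrak h_0(x')+\mathcal L(0,x';\sqrt2\,t,x)\big\}.$$
Its slope $\mathcal X_t=\partial_x\mathfrak h_t$ is a stationary Markov process whose one-time law is white noise.

**Theorem 2.2** (The KPZ fixed point regime)**.** *Under Assumption 2.1, start the chain from $\nu$. Then the finite-dimensional distributions of $(\mathcal X_t^n(\varphi))_{t\ge0,\varphi\in\mathcal S(\mathbb R)}$ converge to those of $\mathcal X$.*

*More generally, suppose that the initial laws have uniformly integrable densities with respect to $\nu$ and that $\mathcal X_0^n$ converges in law. Then the finite-dimensional distributions converge to those of the slope of the KPZ fixed point started from the limiting law.*

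Let $f_{\rm KPZ}$ be the Prähofer–Spohn function [20]. The two-point function of $\mathcal X$ at time $t=2^{-1/2}$ is $f_{\rm KPZ}$.

**Corollary 2.3** (The sound peak)**.** *Start the chain from $\nu$. For $t>0$,*
$$\lim_{n\to\infty}\mathbb E[\mathcal X_t^n(\varphi)\mathcal X_0^n(\psi)]=\iint\frac{\varphi(x)\psi(x')}{(\sqrt2\,t)^{2/3}}\,f_{\rm KPZ}\Big(\frac{x-x'}{(\sqrt2\,t)^{2/3}}\Big)\,dx\,dx'.$$
*If $t_n\to0$, then $\mathcal X^n_{t_n}(\varphi)-\mathcal X^n_0(\varphi)\to0$ in $L^2$.*

**Theorem 2.4** (General potentials)**.** *Let $V$ be smooth and convex, with*
$$V(0)=V'(0)=0,\qquad V''(0)=V^{(4)}(0)=1,\qquad V'''(0)=-1.$$
*Suppose that $V''$ is bounded and that the derivatives of order at most five grow at most exponentially. Let $\alpha=n^{-\kappa}$ and $\beta=n^{-b}$, with $\kappa\ge0$, $\kappa+b<1/2$ and $\kappa+5b>3/2$. Then Theorem 2.2 and Corollary 2.3 hold for the chain with potential $V$, with the same formulas for $y_x$, $c$ and $T_n$.*

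**Remark 2.5.** Up to rescaling and reflection, the conditions on the derivatives at the origin amount to $V'''(0)\ne0$ and $V^{(4)}(0)=V'''(0)^2$. These are the conditions under which [9] obtains a nonlinear SB equation.

**Remark 2.6.** The theorems concern the fluctuation field, that is, the height modulo constants. We do not prove tightness in path space.

## 3. Chaos Estimates for the KPZ Equation

Let $\mathcal H$ be the $L^2$ space of the increments of a standard two-sided Brownian motion $H$, and let $\mathcal N$ be its number operator. Let $\bar P_t$ be the semigroup on $\mathcal H$ of the Cole–Hopf solution of
$$\partial_tH=\tfrac12\partial_x^2H+\tfrac12(\partial_xH)^2+\dot W.$$
For $\ell>0$ put
$$\Phi_\ell(H)=\Phi\big(\ell^{-1/2}H(\ell\,\cdot)\big),\qquad \bar R_\ell=\int_0^\infty e^{-t}\bar P_{\ell^{3/2}t}\,dt .$$
In this section a quantity is *negligible* if it is $O(\ell^{-K})$ for every $K$.

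**Proposition 3.1.** *Let $\Phi$ be a bounded Lipschitz function of finitely many increments, and let $\delta>0$. There are $\Psi^\ell\in\mathcal H$ such that $\|\Psi^\ell-\Phi_\ell\|\to0$ as $\ell\to\infty$ and $\|\mathbf 1_{\mathcal N\ge\ell^\delta}\bar R_\ell\Psi^\ell\|$ is negligible.*

### 3.1. The Pitman Kernel

Let $B$ be a standard two-sided Brownian motion independent of $H$. For $\theta>0$ put
$$H^+(x)=\log\int_{-\infty}^x e^{H(x')+B(x',x)-\theta(x-x')}\,dx',\qquad B^+=H+B-H^+,\qquad Y=H^+-H. \tag{3.1}$$
By the Burke theorem of O'Connell and Yor [19], the increments of $H^+$ and $B^+$ are those of independent standard Brownian motions. Moreover $e^{-Y(x)}$ has the Gamma law of shape $\theta$. We also have
$$dH^+=dB+(e^{-Y}-\theta)\,dx,\qquad e^{Y(x)}=\int_0^\infty e^{B^+(x,x+t)-H^+(x,x+t)-\theta t}\,dt. \tag{3.2}$$
For the second identity, put $\mathcal I(x)=\int_{-\infty}^xe^{H-B+\theta\,\cdot}$. Then $e^Y=\mathcal I/\mathcal I'$ and $e^{B^+-H^+-\theta\,\cdot}=\mathcal I'/\mathcal I^2$, and we integrate.

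Define the Markov operator $Q_\theta F=E[F(H^+)\mid H]$ on $\mathcal H$.

**Lemma 3.2.** *$Q_\theta$ commutes with $\bar P_t$.*

*Proof.* Let $\theta<\theta'$, and let $B_1,B_2$ be independent Brownian motions with drifts $-\theta,-\theta'$. Two successive steps (3.1) integrate $e^{H(x')}$ against
$$e^{B_2(x)-B_1(x')}\int_{x'}^xe^{B_1-B_2}.$$
Put $\mathcal I(x)=\int_{-\infty}^xe^{B_1-B_2}$. A direct computation shows that this kernel is unchanged when $(B_1,B_2)$ is replaced by $(B_1-\log\mathcal I,B_2+\log\mathcal I)$; this is the invariance of [18]. By the Burke theorem, the new pair consists of independent Brownian motions with the drifts interchanged. Hence $Q_\theta Q_{\theta'}=Q_{\theta'}Q_\theta$.

Iterating (3.1) gives the O'Connell–Yor polymer. After $\lfloor tN\rfloor$ steps with parameter $\sqrt N+1/2$ and a spatial shift by $t\sqrt N$, its increments converge in law as $N\to\infty$, jointly with the initial data, to those of the KPZ equation at time $t$ ([11, Theorems 3.9 and 3.10]; see also [17]). Thus $\bar P_t$ is a weak limit of operators commuting with $Q_\theta$. ∎

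Fix $0<\gamma<\min(\delta,1)/30$ and set
$$\theta=\ell^{-1/2+\gamma},\quad r=\ell^{1-6\gamma},\quad d=\ell^{1/2-2\gamma},\quad m=\ell^\gamma,\quad q=\lfloor\log^2\ell\rfloor,\quad Q=Q_\theta .$$
For an interval $I$, let $P_I$ be the projection of $L^2(\mathbb R)$ onto the functions supported in $I$ with zero integral. Let $\mathcal N_I$ be its second quantization. The projection $E_I=\mathbf 1_{\mathcal N_I=0}$ integrates out the Brownian bridge on $I$.

### 3.2. Contraction of High Degrees

**Lemma 3.3.** *For every $K$ there is $c_0\in(0,1)$ such that, for large $\ell$, all intervals $I$ of length $r$ and all bounded $F$,*
$$\|QF\|^2\le\|F\|^2-c_0\|F-E_IF\|^2+C\ell^{-2K}\|F\|_\infty^2 .$$

*Proof.* Take $I=[0,r]$ and $\|F\|_\infty\le1$, and let $\mathcal G=\{Y(0)\ge d\}$. Let $H^\circ$ coincide with $H^+$ to the left of $0$. Let it solve $dH^\circ=dB-\theta\,dx$ on $I$, and the first equation of (3.2) to the right of $I$.

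Since $\theta r\ll d$ and $d^2/r=\ell^{2\gamma}$, on $\mathcal G$ the gap $Y$ stays above $d/2$ throughout $I$, except with negligible probability. The omitted drift is then at most $e^{-d/2}$. By Girsanov's theorem, the laws of $(H,H^+)$ and $(H,H^\circ)$ restricted to $\mathcal G$ are at negligible total variation distance.

The bridge of $H^\circ$ on $I$ is a Brownian bridge, independent of $H$, of $\mathcal G$ and of the rest of $H^\circ$. Therefore, up to negligible errors,
$$\begin{aligned}\|F\|^2-\|QF\|^2&=E\big[(F(H^+)-QF(H))^2\big]\ge E\big[\mathbf 1_{\mathcal G}(F(H^\circ)-QF(H))^2\big]\\&\ge E\big[\mathbf 1_{\mathcal G}(F-E_IF)^2(H^\circ)\big]=E\big[\mathbf 1_{\mathcal G}(F-E_IF)^2(H^+)\big].\end{aligned}$$
It remains to show that, conditionally on the increments of $H^+$, the event $\mathcal G$ has probability at least $c_0$, outside a set of probability $O(\ell^{-2K})$.

Let $t_j=2^jd^2$ for $1\le j\le j_0=\lfloor2\gamma\log_2\ell\rfloor$, so that $\theta\sqrt{t_j}\le1$. The Gaussian variable $\sum_jH^+(0,t_j)/\sqrt{t_j}$ has variance at most $6j_0$. Hence, except with probability $e^{-\Gamma^2j_0/12}$, some $j$ satisfies $H^+(0,t_j)\le\Gamma\sqrt{t_j}$. Choose the constant $\Gamma$ so that this probability is $O(\ell^{-2K})$. We may also assume that $H^+$ oscillates by at most $d$ on each $[t_j,t_j+1]$.

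For such a $j$, the independent motion $B^+(0,\cdot)$ exceeds $(\Gamma+4)\sqrt{t_j}$ throughout $[t_j,t_j+1]$ with probability at least $c_0(\Gamma)>0$. In that case (3.2) gives $Y(0)\ge\sqrt{t_j}\ge d$. ∎

**Lemma 3.4.** *The norm $\|\mathbf 1_{\mathcal N_I\ge m}Q^qF\|$ is negligible, uniformly over intervals $I$ of length $r$ and functions with $\|F\|_\infty\le1$.*

*Proof.* Fix $K$ and an integer $p>K/\gamma$. For a constant $k_0$ to be chosen, put
$$\chi(k)=\big(1-e^{-(k+k_0)/m}\big)^p.$$
Since $e^{-\mathcal N_I/m}$ is a Markov operator, $\chi(\mathcal N_I)$ has norm at most $2^p$ on $L^\infty$. We first show that it almost commutes with $Q$.

Use the independent Brownian motions $a=(H+B)/\sqrt2$ and $a'=(H-B)/\sqrt2$. The transformation (3.1) fixes $a$ and replaces $a'$ by $a'+\sqrt2\,Y$, which is a function of $a'$ alone. Hence $Q=\mathsf j^*\mathsf U\mathsf j$. Here $\mathsf jF=F((a+a')/\sqrt2)$, and $\mathsf U$ is an isometry commuting with the number operator $\mathcal N_I^a$ of $a$.

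If $\mathcal N_IF=kF$, the spectral law of $\mathcal N^a_I$ in the state $\mathsf jF$ is that of a Binomial$(k,1/2)$ variable $X_k$. Different values of $k$ remain orthogonal after applying a function of $\mathcal N_I^a$. Thus
$$\big\|\chi(2\mathcal N^a_I)^{\pm1}\,\mathsf j\,\chi(\mathcal N_I)^{\mp1}-\mathsf j\big\|^2=\sup_kE\Big[\Big(\Big(\frac{\chi(2X_k)}{\chi(k)}\Big)^{\pm1}-1\Big)^2\Big].$$
By concavity of $1-e^{-t}$, the ratio $\chi(2X_k)/\chi(k)$ lies between $1$ and $((2X_k+k_0)/(k+k_0))^p$. Hoeffding's inequality shows that the right side tends to zero as $k_0\to\infty$, uniformly in $m$. Inserting $\chi(2\mathcal N_I^a)^{-1}\chi(2\mathcal N_I^a)$ next to $\mathsf U$, we can therefore fix $k_0$ so that
$$\|\chi(\mathcal N_I)Q\chi(\mathcal N_I)^{-1}-Q\|\le c_0/4 .$$

Let $G_i=\chi(\mathcal N_I)Q^iF$. Then $\|G_i\|_\infty\le2^p$ and $\|E_IG_i\|\le\chi(0)\lesssim\ell^{-K}$. Lemma 3.3 gives
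$$\|G_{i+1}\|\le\|QG_i\|+\tfrac{c_0}4\|G_i\|\le\big(1-\tfrac{c_0}4\big)\|G_i\|+C\ell^{-K}.$$
Hence $\|G_q\|\lesssim\ell^{-K}$. Finally, $\chi(k)\ge(1-e^{-1})^p$ for $k\ge m$. ∎

### 3.3. Proof of Proposition 3.1

Set $\Psi^\ell=Q^q\bar P_2\Phi_\ell$. The law of $H_2(x)-H_0(x)$ does not depend on $x$, so $\|\bar P_2\Phi_\ell-\Phi_\ell\|\to0$. Since $\|Y(x)\|\lesssim1/\theta$, we have $\|Q^q\Phi_\ell-\Phi_\ell\|\lesssim q\ell^{-\gamma}\to0$. This proves the first assertion.

By Lemma 3.2, $u:=\bar R_\ell\Psi^\ell=Q^qU$, where $U=\bar R_\ell\bar P_2\Phi_\ell$ is bounded. Lemma 3.4 therefore applies to $u$.

We next localize $u$. Let $R=\ell^{1+\gamma}$ and write $e^{H_t(x)}=\int Z_t(x',x)e^{H(x')}dx'$. Only times $2\le t\le\ell^{3/2}\log^2\ell$ contribute non-negligibly to $U$, and only finitely many points $|x|\lesssim\ell$ are involved.

We use the tail bounds of [6, Propositions 4.1 and 4.2]. For $\mathsf h_t(x)=t^{-1/3}(\log Z_t(0,t^{2/3}x)+t/24)$, they give, uniformly in $t\ge2$,
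$$P\Big(\sup_x\big(\mathsf h_t(x)+\tfrac14x^2\big)\ge h\ \text{ or }\ \inf_x\big(\mathsf h_t(x)+\tfrac34x^2\big)\le-h\Big)\le Ce^{-h^{3/2}/C}.$$
Take $h=\log\ell$. Outside a negligible event we also have $|H(x')|\le(\ell+|x'|)^{1/2}\log(\ell+|x'|)$ for all $x'$. For $|x'|\ge R$, the term $(x-x')^2/(4t)$ dominates this bound and $t^{1/3}\log\ell$ by a power of $\ell$. Restricting the integral to $[-R,R]$ thus changes $U$ negligibly in $L^2$. The resulting function is bounded and Lipschitz for the uniform norm on $[-R,R]$.

Suppose now that $F$ is bounded and Lipschitz for the uniform norm on $[-R',R']$. Since $\theta\ell=\ell^{1/2+\gamma}$, cutting the integral in (3.1) at $-R'-\ell$ changes $QF$ negligibly. The result is Lipschitz on $[-R'-\ell,R'+\ell]$ with the same constant. After $q$ steps, $u$ is at negligible distance from a function $u'$ of the increments in $[-2R,2R]$.

Cover $[-3R,3R]$ by $N\lesssim\ell^{7\gamma}$ intervals $I$ of length $r$, consecutive ones overlapping by half. If $\varphi$ is supported in $[-2R,2R]$, telescoping its averages over half-intervals gives $\|\varphi\|^2\le CN^2\sum_I\|P_I\varphi\|^2$. So the $k$-th chaos component of $u'$ satisfies
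$$k\|u'_k\|^2\le CN^2\sum_I\langle u'_k,\mathcal N_Iu'_k\rangle\le CN^3m\|u'_k\|^2+CN^2k\sum_I\|\mathbf 1_{\mathcal N_I\ge m}u'_k\|^2 .$$
For $k\ge\ell^\delta\gg N^3m$, the first term on the right can be absorbed on the left. Divide by $k$, sum over $k$ and apply Lemma 3.4. ∎

## 4. The Laguerre Expansion

From now on $\mu=1/T_n\ge n^{-2}$ and $M=\lfloor n^\delta\rfloor$, where $\delta>0$ is small in terms of $\delta_0$. We write $X\preceq Y$ if $X\lesssim M^CY$ with an absolute exponent $C$. Thus any fixed positive power of $\varepsilon$ beats the losses hidden in $\preceq$.

### 4.1. Kernels and the Generator

For a small, finitely supported $w:\mathbb Z\to\mathbb R$, put $r_x=1-sw_x$ and
$$e_w=\prod_xr_x^{-1/s^2}\exp\big(z_x(1-1/r_x)\big).$$
This is the generating function of the Laguerre polynomials, and $\langle e_w,e_{w'}\rangle=\prod_x(1-s^2w_xw'_x)^{-1/s^2}$. We represent $F\in L^2(\nu)$ by symmetric kernels $F_m$ on $\mathbb Z^m$, $m\ge0$, in such a way that $e_w$ has kernels $w^{\otimes m}$. Then
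$$\langle F,G\rangle=\sum_m\frac1{m!}\sum_{\mathbf x}\omega(\mathbf x)F_m(\mathbf x)G_m(\mathbf x),\qquad\omega(\mathbf x)=\prod_x\prod_{0\le i<n_x}(1+s^2i),$$
where $n_x$ counts the coordinates of $\mathbf x$ equal to $x$. The index $m$ is the *degree*. Exchanges act by permuting sites.

For an antisymmetric matrix $K$ with zero row sums, put $A_K=\sum K_{xx'}\xi_x\partial_{\eta_{x'}}$. The operator $A$ corresponds to $K_{xx'}=\mathbf 1_{x'=x+1}-\mathbf 1_{x'=x-1}$. Let $\mathbf x^i$ denote $\mathbf x$ with $x_i$ omitted.

**Lemma 4.1.** *We have*
$$\sigma^{-2}(A_KF)_m(\mathbf x)=\sum_{i,x'}K_{x_ix'}\big[F_m(\mathbf x^i,x')-sF_{m+1}(\mathbf x,x')\big]-s\sum_{i\ne j}K_{x_ix_j}U_{ij}(\mathbf x), \tag{4.1}$$
*where*
$$U_{ij}(\mathbf x)=F_{m-1}(\mathbf x^i)-sF_m(\mathbf x^i,x_j)+s^2F_{m+1}(\mathbf x,x_j).$$

*Proof.* We have $A_K=\beta^2\sum K_{xx'}z_xz_{x'}\partial_{z_{x'}}$ and $z_xe_w=s^{-2}r_x(1-sr_x\partial_{w_x})e_w$. Using antisymmetry and the vanishing row sums,
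$$A_Ke_w=\sigma^2\sum_{x,x'}K_{xx'}\,w_{x'}r_x\big(\partial_{w_x}-sr_{x'}\partial_{w_x}\partial_{w_{x'}}\big)e_w .$$
Reading off the kernels gives (4.1). The term containing $w_xw_{x'}\partial_{w_x}\partial_{w_{x'}}$ cancels by antisymmetry. ∎

Adding one point changes $\omega$ by a factor at most $1+s^2m$. So if the rows of $K$ are uniformly summable, each term in (4.1) has norm $\preceq1$ on degrees at most $M+2$. The same holds for $S$. In particular, all functions of bounded degree belong to the domain of $L$.

A configuration $\mathbf x\in\mathbb Z^m$ determines a partition $\varrho$ of $\{1,\dots,m\}$ into blocks of equal coordinates. If there are $k$ blocks, we call $p=m-k$ the *excess*. On configurations of type $\varrho$, the kernel $F_m$ is a function $F^\varrho$ on the set $\mathbb Z^k_{\ne}$ of distinct points, and $\omega$ is a constant $\omega_\varrho$. For $m\le M+2$,
$$\sum_{\varrho\text{ of excess }p}\omega_\varrho\le(CM^3)^p. \tag{4.2}$$

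### 4.2. Smooth Kernels and Traces

We represent elements of $\mathcal H$ by their Wiener chaos kernels, normalized so that $\|F\|^2=\sum_m\|F_m\|^2/m!$. Let $\Pi$ be the projection onto degrees at most $M$ and frequencies in $[-\varepsilon,\varepsilon]$ in each variable, and let $\mathcal B=\Pi\mathcal H$. Restricting kernels to the lattice defines a map $\iota:\mathcal B\to L^2(\nu)$.

On the lattice, $\partial$ and $\nabla$ denote the Fourier multipliers of the derivatives on $[-\pi,\pi]$. They are comparable to the discrete gradients. For a function $g$ of $k\le M+2$ variables, put $[g]^2=\mu\|g\|^2+\|\nabla g\|^2$. A *trace* $\mathrm{Tr}_pg$ is the restriction of $g$ to a set given by $p$ independent equations $x_i-x_j=d_{ij}$. It is a function of $k-p$ variables.

**Lemma 4.2.** *If $g$ has frequencies in $[-\varepsilon,\varepsilon]^k$, then*
$$\|\mathrm{Tr}_pg\|\le\varepsilon^{p/2}\|g\|,\qquad\||\partial|^{1/2}\mathrm{Tr}_pg\|\preceq\varepsilon^{(p-1)/2}[g]\quad(p\ge1),\qquad\|\mathrm{Tr}_pg\|\preceq\varepsilon^{(p-2)/2}[g]\quad(p\ge2).$$
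*For an arbitrary $g$ on $\mathbb Z^k$, we have $\||\partial|^{1/2}\mathrm{Tr}_1g\|+\|\mathrm{Tr}_2g\|\preceq[g]$. Here $\partial$ acts on any one of the remaining variables.*

*Proof.* The Fourier transform of a trace is an integral of $\widehat g$, times a phase, over $p$ of the original frequencies $q_1,\dots,q_p$. The Schwarz inequality gives the first bound. For the others, use the Schwarz inequality with the weight defining $[g]$, together with
$$\int\frac{dq_1}{q_1^2+k_*^2/M}\lesssim\frac{M^{1/2}}{|k_*|},\qquad\iint_{[-\pi,\pi]^2}\frac{dq_1\,dq_2}{\mu+q_1^2+q_2^2}\lesssim\log n .$$
Here $k_*$ is the frequency dual to the differentiated variable. The same computation on the torus gives the lattice bounds. In the first three bounds, lattice and continuum norms agree because all frequencies are smaller than $\pi$. ∎

By (4.2) and Lemma 4.2, the part of $\iota v$ carried by configurations with a coincidence has norm $\preceq\varepsilon^{1/2}\|v\|$. In particular, $\|\iota\|\le2$ for large $n$.

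### 4.3. Extension Across the Diagonals

For $g$ on $\mathbb Z^k_{\ne}$, put $\mathcal D(g)=\sum_x\|\mathsf E_{x,x+1}g-g\|^2$. Writing a transposition as a product of adjacent ones gives
$$\sum_x\|\mathsf E_{x,x+d}\,g-g\|^2\le4d^2\,\mathcal D(g). \tag{4.3}$$

**Lemma 4.3.** *For $k\le M+2$, the function $g$ has an extension $\tilde g$ to $\mathbb Z^k$ with $\|\tilde g\|\le2\|g\|$ and $\|\nabla\tilde g\|^2\preceq\mathcal D(g)$. The extension is symmetric if $g$ is.*

*Proof.* We first claim that, for $\mathbf d\in\mathbb Z^k$ with $|\mathbf d|_\infty\le2k^2$,
$$\sum_{\mathbf x:\ \mathbf x,\,\mathbf x+\mathbf d\in\mathbb Z^k_{\ne}}|g(\mathbf x+\mathbf d)-g(\mathbf x)|^2\preceq\mathcal D(g). \tag{4.4}$$
Move from $\mathbf x$ to $\mathbf x+\mathbf d$ in $k$ steps. At step $i$, transpose the current position of point $i$ with $x_i+d_i$. This does not move the points already placed. The total displacement of the points not yet placed grows by at most $2k^2$ per step, so each transposition has length $O(k^3)$. The configuration after step $i$ determines $x_1,\dots,x_i$, hence the transpositions used, hence $\mathbf x$. Now (4.4) follows from (4.3) and the Schwarz inequality.

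Let $\mathbf U$ be uniform on $\{1,\dots,k^2\}^k$. For every $\mathbf x$, the event $\mathbf x+\mathbf U\in\mathbb Z^k_{\ne}$ has probability at least $1/2$. Let $\bar g(\mathbf x)$ be the conditional mean of $g(\mathbf x+\mathbf U)$ given this event. Then $\|\bar g\|^2\le2\|g\|^2$. By (4.4), both $\|\nabla\bar g\|^2$ and $\|\bar g-g\|^2_{\ell^2(\mathbb Z^k_{\ne})}$ are $\preceq\mathcal D(g)$. Take $\tilde g=g$ on $\mathbb Z^k_{\ne}$ and $\tilde g=\bar g$ elsewhere. ∎

## 5. Comparison with the Burgers Generator

### 5.1. The Two Resolvent Equations

For sequences of kernels define
$$\mathsf d(G,F)=\frac12\sum_m\frac1{m!}\int\nabla G_m\cdot\nabla F_m,\qquad\mathsf b(G,F)=\frac12\sum_m\frac1{m!}\int G_{m+2}(x,x,\mathbf x)\,\partial_xF_{m+1}(x,\mathbf x)\,dx\,d\mathbf x,$$
and
$$\mathcal E(G,F)=-\mathsf d(G,F)-\varepsilon\,\mathsf b(G,F)+\varepsilon\,\mathsf b(F,G).$$
On the lattice we use the same formulas with sums. Put $[F]^2=\mu\|F\|^2+\mathsf d(F,F)$ for such sequences, and $[f]^2=\mu\|f\|^2+D(f)$ for $f\in L^2(\nu)$.

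Let $\bar P^\varepsilon_t$ be the semigroup on $\mathcal H$ of the SB equation
$$\partial_ty=\tfrac12\partial_x^2y+\tfrac\varepsilon2\partial_x(y^2)+\partial_x\dot W.$$
We use the following description of its generator [13, 10]. The identification with the Cole–Hopf solution is in [12].

**Proposition 5.1.** *For $\Psi\in\mathcal H$, the function $u=\mu\int_0^\infty e^{-\mu t}\bar P_t^\varepsilon\Psi\,dt$ satisfies $[u]^2\le\mu\|\Psi\|^2$. Moreover,*
$$\mu\langle G,u\rangle-\mathcal E(G,u)=\mu\langle G,\Psi\rangle$$
*for every $G$ of bounded degree with kernels in $H^1$.*

In Fourier variables, $\mathsf b(G,F)$ involves two frequencies $k_1,k_2$ of $G$ and the frequency $k_1+k_2$ of $F$. Let $\mathsf b^{\rm out}$ be the part in which one of these three exceeds $\varepsilon$ in modulus. There $k_1^2+k_2^2\ge\varepsilon^2/2$, so $\int dk_1/(k_1^2+k_2^2)\lesssim1/\varepsilon$. For degrees at most $M+2$, on the line or on the lattice, the Schwarz inequality gives
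$$\varepsilon\,|\mathsf b^{\rm out}(G,F)|\preceq\varepsilon^{1/2}[G][F]. \tag{5.1}$$

We now put the chain in the moving frame. Let $\tau$ be the unitary shift that acts on kernels by $\mathbf x\mapsto\mathbf x+(1,\dots,1)$. Its spectrum is continuous on the complement of the constants. Hence $\tau=e^{\mathsf P}$ for a real skew-adjoint operator $\mathsf P$ with $\|\mathsf P\|\le\pi$. This operator commutes with $L$ and $S$ and preserves degree. On $\iota\mathcal B$ it acts as $\sum_i\partial_{x_i}$. Set $L'=L-c\mathsf P$.

Fix $g\in L^2(\nu)$ with $\|g\|\le1$, and let $f=\mu(\mu-L'^*)^{-1}g$. By (2.1), $[f]^2\le\mu$. For $m\le M+1$, restrict $f_m$ to distinct points and extend it by Lemma 4.3. Call the resulting sequence $\tilde f$. Let $\hat f\in\mathcal H$ be obtained from $\tilde f$ by discarding all frequencies outside $[-\varepsilon,\varepsilon]$. Then $\|\hat f\|\le2$ and $[\hat f]\le[\tilde f]\preceq\mu^{1/2}$. By the observation after Lemma 4.2,
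$$|\langle f,\iota v\rangle-\langle\hat f,v\rangle|\preceq\varepsilon^{1/2}\|v\|,\qquad v\in\mathcal B. \tag{5.2}$$

**Proposition 5.2.** *For $v\in\mathcal B$,*
$$|\langle f,L'\iota v\rangle-\mathcal E(\hat f,v)|\preceq\varepsilon^{1/2}\mu^{1/2}[v].$$

The rest of this section proves this estimate. We write $v$ for $\iota v$.

### 5.2. Removing the Dispersion

For $j\ge1$ let
$$Z_{x,j}=\mathsf E_{x,x+j}A\,\mathsf E_{x,x+j}-A.$$
This operator has the form $A_K$, with $K$ supported on the block $B_x=\{x-1,\dots,x+j+1\}$. Let $A^{(d)}$ be the analogue of $A$ with range $d$, so that $A^{(1)}=A$ and $A^{(0)}=0$. Listing the bonds affected by the exchange gives
$$\sum_xZ_{x,j}=2A^{(j+1)}-2A^{(j-1)}-4A.$$
The matrix of $A^{(d)}$ has symbol $2i\sin dk$. So the matrix of $\sum_xZ_{x,j}$ has symbol $8i\sin k\,(\cos jk-1)$.

Choose a smooth, even, $2\pi$-periodic function equal to $k/\sin k$ on $[-1,1]$. Expand it as $1+4\sum_{j\ge1}a_j(\cos jk-1)$, with rapidly decaying $a_j$, and put
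$$\tilde A=A+\sum_ja_j\sum_xZ_{x,j}.$$
Then $\tilde A=A_K$ with $K_{xx'}=2J(x'-x)$, where $J$ is odd and rapidly decaying. For every function $h$ with frequencies in $[-1,1]$,
$$\sum_dJ(d)\,h(x+d)=h'(x). \tag{5.3}$$
We estimate separately the two brackets in
$$L'=\big(\alpha\tilde A-c\mathsf P\big)+\Big(S-\alpha\sum_ja_j\sum_xZ_{x,j}\Big). \tag{5.4}$$

### 5.3. The Nonlinear Part

**Lemma 5.3.** *We have*
$$\big|\langle f,(\alpha\tilde A-c\mathsf P)v\rangle+\varepsilon\mathsf b(\tilde f,v)-\varepsilon\mathsf b(v,\tilde f)\big|\preceq\varepsilon[f][v].$$

*Proof.* By (4.1) and (5.3), the transport term cancels exactly. The $m$-th kernel of $(\alpha\tilde A-c\mathsf P)v$ is
$$-\frac\varepsilon2\sum_i\partial_{x_i}\big[v_{m+1}(\mathbf x,x_i)\big]-\varepsilon\sum_{i<j}J(x_j-x_i)\,(U_{ij}-U_{ji})(\mathbf x), \tag{5.5}$$
where $U_{ij}$ is built from $v$. We repeatedly use one consequence of the symmetry of $v$:

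$(\ast)$ If $k$ arguments of $v$ are all set equal to $x$, then the partial derivative in one of them is $k^{-1}$ times the derivative in $x$ of the trace.

Fix $m$ and a partition $\varrho$ of excess $p$. Let $\phi$ be the extension of $f^\varrho$ given by Lemma 4.3, and put $[v]_m=[v_{m-1}]+[v_m]+[v_{m+1}]$. Call a term *admissible* if it is $\preceq\varepsilon^{(p-1)_+/2}[\phi][v]_m$. By (4.2), Lemma 4.3 and the Schwarz inequality, the admissible terms, summed over $m$ and $\varrho$ with weights $\omega_\varrho/m!$, are $\preceq[f][v]$. We omit the common factor $\varepsilon$ in (5.5).

*The first sum in (5.5).* By $(\ast)$, each term is a bounded multiple of $\sum_{\mathbb Z^k_{\ne}}\phi\,\partial W$, where $W$ is a trace of $v_{m+1}$ of order $p+1$. If $N(\mathbf x)$ is the number of coinciding pairs of variables, then
$$\mathbf 1_{\mathbb Z^k_{\ne}}=1-N+(N-1)_+ .$$
We treat these three parts in reverse order.

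- The last part is supported where two independent equations hold. It contributes $\preceq\|\mathrm{Tr}_2\phi\|\,\|\partial W\|$, which is admissible by Lemma 4.2.
- In the middle part we restrict to one diagonal. By $(\ast)$, $\partial W$ becomes a bounded multiple of the derivative along that diagonal of a trace $W'$ of order $p+2$. Summation by parts bounds it by $C\|\nabla\phi\|\,\|W'\|$, which is admissible.
- The first part is at most $\|\nabla\phi\|\,\|W\|$, which is admissible if $p\ge1$. For $p=0$ it gives exactly $\varepsilon\mathsf b(v,\tilde f)$.

*The second sum in (5.5).* Since $J(0)=0$, the indices $i$ and $j$ lie in different blocks. Call the variables of these blocks $x$ and $x'$, and put $G=(U_{ij}-U_{ji})^\varrho$. This smooth function vanishes at $x'=x$. Write its restriction $G_d$ to $x'=x+d$ as an integral of derivatives of $v$. Lemma 4.2 then gives
$$\|G_d\|\preceq|d|\,\varepsilon^{p/2}[v]_m.$$

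First drop the requirement that the variables be distinct. The added configurations satisfy $x'=x+d$ and one further independent equation. The error is therefore $\preceq\sum_d|J(d)|\,\|\mathrm{Tr}_2\phi\|\,\|G_d\|$, which is admissible.

Next replace $\phi(x,x+d,\cdot)$ by $\phi(x,x,\cdot)$. The error is $\lesssim\sum_d|dJ(d)|\,\|\nabla\phi\|\,\|G_d\|$, again admissible. By (5.3), the sum over $d$ is now
$$\sum\phi(x,x,\cdot)\,\partial_{x'}G(x,x',\cdot)\big|_{x'=x}.$$
By $(\ast)$, the second factor is a bounded combination of the $x$-derivatives of traces of $v_{m-1}$, $v_m$ and $v_{m+1}$. Their orders are $p$, $p+1$ and $p+2$. A trace $W$ of positive order contributes at most $\||\partial|^{1/2}\mathrm{Tr}_1\phi\|\,\||\partial|^{1/2}W\|$, which is admissible. The only remaining term has $p=0$ and involves $v_{m-1}$. It gives exactly $-\varepsilon\mathsf b(\tilde f,v)$. ∎

### 5.4. The Local Terms

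Since $a_j$ decays rapidly, the terms with $j>\varepsilon^{-1/4}$ in (5.4) are smaller than any power of $1/n$. So let $j\le\varepsilon^{-1/4}$. Polynomial factors in $j$ are harmless.

We expand $v$ on the block $B_x$. Let $v_x^0(\mathbf x)$ be the value of $v$ after all arguments lying in $B_x$ are moved to $x$. Let $v^1_x(\mathbf x)$ be the sum, over these arguments, of the change in that value when one of them is restored to its position. Put $v_x^2=v-v^0_x-v_x^1$. Call a configuration *simple* if its points are distinct and exactly one of them lies in $B_x$. Then $v_x^2$ vanishes on simple configurations.

**Lemma 5.4.** *We have $\sum_x(\|v-v_x^0\|^2+\|v^1_x\|^2)\preceq j^C[v]^2$. If only non-simple configurations are counted, the same sum is $\preceq j^C\varepsilon[v]^2$. In particular,*
$$\sum_x\|v_x^2\|^2\preceq j^C\varepsilon[v]^2.$$

*Proof.* Both functions vanish unless some argument lies in $B_x$. Fix the $k\ge1$ arguments that do, their positions relative to $x$, and the partition of the other arguments, of excess $p$. Each function is then a sum of $k$ integrals of first derivatives of $v$ over intervals of length $O(j)$. As a function of $x$ and of the other variables, each integrand is a trace of order $k-1+p$. The contribution to the squared norm is thus $\lesssim(kj)^2\varepsilon^{k-1+p}[v]^2$.

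The number of choices, counted with the weight $\omega$, is at most $(CjM^2)^k(CM^3)^p$. The resulting series converges. The term $k=1$, $p=0$ corresponds to the simple configurations, and all other terms carry a factor $\varepsilon$. ∎

Let $\mathrm{Sym}_x$ be the average over the permutations of $B_x$. We claim that
$$Z_{x,j}v_x^0=0,\qquad\mathrm{Sym}_xZ_{x,j}v_x^1=0. \tag{5.6}$$
By linearity it suffices to check this on $e_w$. Then $v^0_x$ depends on the block only through $\sum_{B_x}z$, which $Z_{x,j}$ conserves. The function $v_x^1$ is $v_x^0$ times an affine function of $z|_{B_x}$. Finally, $Z_{x,j}z_{x'}=\beta^2z_{x'}\sum_{x''}K_{x''x'}z_{x''}$ has zero symmetrization, because the columns of $K$ sum to zero.

**Lemma 5.5.** *We have*
$$\Big|\langle f,Sv\rangle-\alpha\sum_{j\le\varepsilon^{-1/4}}a_j\sum_x\langle f,Z_{x,j}v_x^1\rangle+\mathsf d(\hat f,v)\Big|\preceq\varepsilon^{1/2}[f][v].$$

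*Proof.* Let $G_x$ be either $\alpha Z_{x,j}v^1_x$ or $\frac12(\mathsf E_{x,x+1}-1)v=\frac12(\mathsf E_{x,x+1}-1)(v-v^0_x)$. In the second case take $B_x=\{x,x+1\}$, for which Lemma 5.4 also holds. In both cases $\mathrm{Sym}_xG_x=0$.

Let $K_x$ be the corresponding one-particle matrix on $B_x$. It is $\alpha\sigma^2K$ in the first case and half the bond Laplacian in the second. Its rows and columns sum to zero. Let $d\Gamma(K_x)$ apply $K_x$ to each argument and sum the results, and let $G_x^0$ be the restriction of $d\Gamma(K_x)v$ to simple configurations. Then $\mathrm{Sym}_xG_x^0=0$.

After multiplication by $\alpha\sigma^2$, every term of (4.1) except the first carries a factor $\varepsilon$. Hence Lemma 5.4 gives $\sum_x\|G_x-G_x^0\|^2\preceq j^C\varepsilon[v]^2$. Writing permutations as products of adjacent exchanges, we have $\sum_x\|f-\mathrm{Sym}_xf\|^2\lesssim j^CD(f)$. So we may replace $G_x$ by $G_x^0$, at a cost $\preceq j^C\varepsilon^{1/2}[f][v]$.

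The pairing $\langle f,G_x^0\rangle$ is the unweighted lattice pairing of $\tilde f$ with $d\Gamma(K_x)v$, restricted to simple configurations. We remove this restriction. Since the rows and columns of $K_x$ sum to zero, the added terms are products of a gradient of $\tilde f$ and a gradient of $v$. In each of them, two arguments of $v$ are within distance $O(j)$. By the first bound of Lemma 4.2, their total is $\preceq j^C\varepsilon^{1/2}[f][v]$.

Now sum over $x$ and $j$. We obtain the pairing of $\tilde f$ with $v$ multiplied, in Fourier variables, by $\sum_i\psi(k_i)$. Up to the tail in $j$,
$$\psi(k)=\cos k-1+ic(\sin k-k)=-\tfrac12k^2+O(\varepsilon k^2)\qquad\text{for }|k|\le\varepsilon .$$
This pairing equals $-\mathsf d(\hat f,v)$, up to an error $\preceq\varepsilon[f][v]$. ∎

### 5.5. The Commutator Estimate

The remaining term $Z_{x,j}v^2_x$ need not have zero symmetrization. To control it we use the equation satisfied by $f$.

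**Lemma 5.6.** *If the functions $F_x$ have degree at most $M$, then*
$$\alpha\Big|\sum_x\langle f,Z_{x,j}F_x\rangle\Big|\preceq j\,\mu^{1/2}\Big(\sum_x\|F_x\|^2\Big)^{1/2}.$$

*Proof.* With $\mathsf E=\mathsf E_{x,x+j}$, we have $Z_{x,j}=(\mathsf E-1)A\mathsf E+A(\mathsf E-1)$. For the first term, move $\mathsf E-1$ onto $f$. Then use (4.3) and $\|A\mathsf EF_x\|\preceq\|F_x\|$.

For the second term, the resolvent equation gives
$$\alpha\langle f,A(\mathsf E-1)F_x\rangle=\langle(\mathsf E-1)h,F_x\rangle,$$
where $h$ is the part of degree at most $M$ of $\mu f-\mu g-Sf-c\mathsf Pf$. On these degrees, $S$ and $\mathsf P$ have norm $\preceq1$ and commute with $S$. Hence $D(h)\preceq D(f)+\mu^2\lesssim\mu$, and (4.3) applies again. ∎

*Proof of Proposition 5.2.* Apply Lemma 5.6 with $F_x=v_x^2$, using Lemma 5.4. Combine the result with (5.4), (5.6) and Lemmas 5.3 and 5.5. Finally, (5.1) allows us to replace $\tilde f$ by $\hat f$ in both terms involving $\mathsf b$. ∎

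## 6. Proof of Theorem 2.2: The KPZ Fixed Point

### 6.1. Convergence of Resolvents and Semigroups

Let $\mathfrak P_t$ be the semigroup of $\mathcal X$ on $\mathcal H$, and put $\mathfrak R=\int_0^\infty e^{-t}\mathfrak P_t\,dt$. Define $\iota_n\Phi=\iota\Pi\Phi_n$, where $\Phi_n$ is the dilation introduced in Section 3. Then $\|\iota_n\|\le2$.

Let $\Phi$ be as in Proposition 3.1, and put $\ell=\varepsilon^2n\in[n^{2\delta_0},n]$. Rescaling space by $\varepsilon^2$ and time by $\varepsilon^4$ turns $\bar P_t^\varepsilon$ into $\bar P_t$. It turns the scales $(n,T_n)$ into $(\ell,\ell^{3/2})$ and preserves the chaos degree.

For continuous initial data of at most linear growth, the rescaled KPZ equation converges in law to the KPZ fixed point, locally uniformly ([25, Theorem 1.8]; see also [21, 24]). By dominated convergence, $\|\bar R_\ell\Phi_\ell-(\mathfrak R\Phi)_\ell\|\to0$. Proposition 3.1 therefore provides $\Psi$ and $u$, related as in Proposition 5.1, such that
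$$\|\Psi-\Phi_n\|\to0,\qquad\|u-(\mathfrak R\Phi)_n\|\to0,\qquad\|\mathbf 1_{\mathcal N>M}u\|\le n^{-3}. \tag{6.1}$$

Let $v=\Pi u$, so that $[v]\le[u]\lesssim\mu^{1/2}$. Take $g$ and $f$ as in Section 5.1. By (5.2) and Proposition 5.2,
$$\mu\langle g,\iota v\rangle=\langle f,(\mu-L')\iota v\rangle=\mu\langle\hat f,v\rangle-\mathcal E(\hat f,v)+o(\mu). \tag{6.2}$$
On the right we may replace $v$ by $u$. The frequencies of $u$ outside $[-\varepsilon,\varepsilon]$ enter only through $\mathsf b^{\rm out}$, which is controlled by (5.1). The remaining terms of degree above $M$ contribute $\preceq n^{-3}$, by (6.1).

By Proposition 5.1, the right side of (6.2) is therefore $\mu\langle\hat f,\Psi\rangle+o(\mu)$. By (6.1) and (5.2), this equals $\mu\langle f,\iota_n\Phi\rangle+o(\mu)$. All errors are uniform over $\|g\|\le1$. Taking the supremum over $g$, we obtain
$$\|\mu(\mu-L')^{-1}\iota_n\Phi-\iota_n\mathfrak R\Phi\|\to0.$$
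This extends by density to every $\Phi\in\mathcal H$. The Trotter–Kurtz theorem [8, Chapter 1, Theorem 6.1] now gives
$$\sup_{t\le t_0}\|e^{T_ntL'}\iota_n\Phi-\iota_n\mathfrak P_t\Phi\|\to0\qquad\text{for all }t_0>0,\ \Phi\in\mathcal H. \tag{6.3}$$

### 6.2. Identification of the Finite-Dimensional Distributions

It suffices to consider test functions with compactly supported Fourier transform. Let $\mathcal C$ be the class of continuous functions of polynomial growth of finitely many variables $\mathcal X(\varphi_i)$ with such test functions. Put $\iota_{n,t}=e^{-cT_nt\mathsf P}\iota_n$, which translates all kernels by $cT_nt$. Viewing $\mathcal X_t^n$ as a function of the configuration, we claim that
$$\|\iota_{n,t}F-F(\mathcal X^n_t)\|\to0,\qquad F\in\mathcal C. \tag{6.4}$$
Indeed,
$$y_xe_w=\big(w_x+\partial_{w_x}-2sw_x\partial_{w_x}+s^2w_x^2\partial_{w_x}\big)e_w.$$
The first two terms give the Gaussian multiplication formula. After summation against $n^{-1/2}\varphi((x-cT_nt)/n)$, the other two have norm $O(n^{-1/2})$ on any fixed degree. So (6.4) holds for polynomials, by induction on the degree. It extends to $\mathcal C$ by the density of polynomials and the central limit theorem with convergence of moments.

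By density again, for bounded $F\in\mathcal C$ and any $\Phi\in\mathcal H$,
$$\|F(\mathcal X_t^n)\,\iota_{n,t}\Phi-\iota_{n,t}(F\Phi)\|\to0. \tag{6.5}$$

Let $0\le t_1<\dots<t_k$, and let $F_1,\dots,F_k\in\mathcal C$ be bounded. Apply the Markov property, using (6.3) and (6.5) alternately. We obtain
$$\mathbb E\Big[\prod_iF_i(\mathcal X^n_{t_i})\,\Big|\,\eta(0)\Big]-\iota_n\Phi\longrightarrow0\quad\text{in }L^2(\nu),\qquad\Phi=\mathfrak P_{t_1}\big(F_1\mathfrak P_{t_2-t_1}(F_2\cdots)\big). \tag{6.6}$$
Integration against $\nu$ proves the first assertion of Theorem 2.2.

For the second assertion, uniform integrability implies that the limiting initial law is absolutely continuous with respect to white noise. Approximate $\Phi$ in $\mathcal H$ by uniformly bounded elements of $\mathcal C$. Then (6.4), (6.6) and uniform integrability give the convergence of the expectations. ∎

Corollary 2.3 follows by applying (6.3) and (6.4) to linear functions. For its second statement, use the uniformity in (6.3) and the strong continuity of $\mathfrak P_t$.

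## 7. Proof of Theorem 2.4: General Potentials

A superscript $V$ marks the objects of the new chain. Unmarked objects belong to the Toda chain with the same parameters. Since $V''$ is bounded, the ring dynamics converge and (2.1) holds. Each exponential moment of the marginal of $\nu^V$ is bounded uniformly for small $\beta$ [9, Lemma 2.2]. By Taylor's theorem, $V_\beta$ and $V_\beta'$ differ from their Toda counterparts by $O(\beta^3e^{C|\eta|})$.

Let $p_0=1$, $p_1=y$, $p_2,\dots$ be the orthonormal Laguerre polynomials, viewed as functions of $\eta$. Fix a large integer $k_0$. Under $\nu^V$, the Gram matrix of $p_0,\dots,p_{k_0}$ is $I+O(\beta^3)$. Let $p_0^V,\dots,p^V_{k_0}$ be their Gram–Schmidt orthonormalization.

Define $\mathcal U:L^2(\nu)\to L^2(\nu^V)$ by sending $\prod_xp_{k_x}(\eta_x)$ to $\prod_xp^V_{k_x}(\eta_x)$ if all $k_x\le k_0$, and to zero otherwise. This is a partial isometry that commutes with exchanges and shifts.

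**Lemma 7.1.** *Let $F$ have degree at most $M$ and all one-site degrees smaller than $k_0$. Then, for $f\in L^2(\nu^V)$,*
$$|\langle f,(A^V\mathcal U-\mathcal UA)F\rangle|\preceq\beta^3\big(D(f)^{1/2}\|F\|+\|f\|\,D(F)^{1/2}\big).$$

*Proof.* Write $A=\sum_xA_x$, with
$$A_x=(\xi_x-\lambda)\partial_{\eta_{x+1}}-(\xi_{x+1}-\lambda)\partial_{\eta_x},$$
and decompose $A^V$ in the same way. Each bond operator is antisymmetric for its own invariant measure, and $A_x$ raises one-site degrees by at most one. On the finite-dimensional two-site space in question, the estimates above give $A_x^V\mathcal U-\mathcal UA_x=\beta^3\mathsf B_x$, with $\mathsf B_x$ uniformly bounded. The operator $\mathsf B_x$ anticommutes with $\mathsf E_{x,x+1}$ and annihilates functions independent of the two sites. Its range has mean zero conditionally on the other sites.

Split $F=F_x^++F_x^-$ into its even and odd parts under $\mathsf E_{x,x+1}$. The function $\mathsf B_xF_x^+$ is odd, and $\sum_x\|\mathsf B_xF_x^+\|^2\lesssim M\|F\|^2$. This gives the first term of the bound.

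Every orthogonal (Hoeffding) component of $\mathsf B_xF_x^-$ involves at most $M+2$ sites, including $x$ or $x+1$. Hence
$$\Big\|\sum_x\mathsf B_xF_x^-\Big\|^2\lesssim M\sum_x\|F_x^-\|^2\lesssim M\,D(F),$$
which gives the second term. ∎

Let $f^V=\mu(\mu-(L^V-c\mathsf P)^*)^{-1}g$ with $\|g\|\le1$, and put $f=\mathcal U^*f^V$. Then $[f]^2\le\mu$. In Sections 5 and 6.1, the resolvent equation for $f$ was used only twice more. It was tested against $\iota v$ in (6.2), and against $\sum_x(\mathsf E_{x,x+j}-1)v_x^2$ in Lemma 5.6.

By Lemma 5.4, both test functions satisfy $\|F\|\preceq j^C$ and $D(F)\preceq j^C\mu$. For large $k_0$, the counting in that lemma also shows that their components with a one-site degree at least $k_0$ have norm $O(n^{-3})$. By Lemma 7.1, the equation therefore holds for these test functions, with $\mathcal U^*g$ in place of $g$, up to an error
$$\preceq j^C\alpha\beta^3\mu^{1/2}\lesssim j^C\mu\,n^{-(\kappa+5b-3/2)/2}.$$
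For small $\delta$, the total error is $o(\mu)$. We obtain (6.3) for the new chain, with $\mathcal U\iota_n$ in place of $\iota_n$.

Finally, $p_1^V-y^V=O(\beta^3)$ in $L^2(\nu^V)$. Multiplication by $p_1^V$ and multiplication by $p_1$ are intertwined exactly by $\mathcal U$ at sites of degree zero. The other sites contribute $O(n^{-1/2})$ to the field on any fixed degree. So (6.4) persists, and the rest of Section 6.2 applies without change. ∎
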